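\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title{Doubly slice knots and Borromean surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\equiv1\pmod 4$, Orson and Powell studied non doubly slice $n$-knots whose exteriors are $\Z[\Z]$-homology equivalent to those of doubly slice knots. We show that, for $n\geq2$, such knots exist precisely when $n$ is odd, and that they then occur at every depth of the derived series. For each $n\geq4$ we construct strongly algebraically doubly slice knots with group $\Z$ that are not doubly slice. For every $n\geq1$, including the classical dimension, we construct knots that are stably doubly slice but not doubly slice.
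\end{abstract}

\maketitle

\section{Introduction}

An $n$-knot $K\subset S^{n+2}$ is \emph{doubly slice} if it is the intersection of the equator of $S^{n+3}$ with an unknotted $(n+1)$-sphere. It is \emph{stably doubly slice} if $K\#L$ is doubly slice for some doubly slice knot $L$, that is, if $K$ vanishes in the double concordance group $\mathcal{DC}_n$. The knots and double slicings that we construct are smooth, except in Theorem~\ref{thm:odd}(b). Our obstructions all apply in the locally flat topological category.

The first obstructions to double sliceness come from the infinite cyclic cover \cite{Sum71,Lev83}, and Ruberman \cite{Rub83,Rub88} found further ones of Casson--Gordon type. The main theorem of Orson and Powell \cite{OP22} gives, for $n=4\ell-3\geq5$, infinitely many non doubly slice $n$-knots on which Ruberman's invariants vanish and whose exteriors are $\Z[\Z]$-homology equivalent, relative to the boundary, to exteriors of doubly slice knots. They asked about the remaining dimensions, about deeper terms $\pi^{(d)}$ of the derived series, and about knots with group $\Z$. Our first theorem determines the range of dimensions $n\geq2$ in which their statement holds, and strengthens it throughout that range. We write $X_K$ for the exterior of $K$.

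\begin{theorem}\label{thm:odd}
Let $n\geq2$.

\textup{(a)} If $n$ is odd, then for every $d\geq1$ there are infinitely many pairwise non-isotopic, non doubly slice $n$-knots $K$ with the following properties.
\begin{enumerate}
\item There is a doubly slice knot $J$ and a map $X_K\to X_J$ that is the identity on the boundary and induces isomorphisms on the fundamental group $\pi$ and on homology with $\Z[\pi/\pi^{(d)}]$ coefficients.
\item Every prime power branched cyclic cover of $K$ has trivial first homology, so Ruberman's invariants give no obstruction.
\item $K$ is strongly algebraically doubly slice and stably doubly slice.
\end{enumerate}
For $d=1$ the groups $\pi$ may be taken to be metabelian.

\textup{(b)} If $n$ is even, there are no such knots. Indeed, suppose there is a $\Z[\Z]$-homology equivalence, in either direction and equal to the identity on the boundary, between $X_K$ and the exterior of a doubly slice knot. Then $K$ is topologically doubly slice.
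\end{theorem}

In part (a), every signature defect associated with $\pi/\pi^{(d)}$ takes the same value on $K$ as on $J$. So each stage of the derived series carries new obstructions, which answers the third question of \cite[\S1]{OP22}. Part (b) shows that in even dimensions one must look for examples of a different kind. Strong algebraic double sliceness, recalled in Section~\ref{sec:abelian}, is the condition introduced in \cite{OP22} to encompass the known abelian obstructions.

\begin{theorem}\label{thm:cyclic}
For every $n\geq4$ there are infinitely many $n$-knots with group $\Z$ that are strongly algebraically doubly slice and stably doubly slice, but are not doubly slice.
\end{theorem}

Orson and Powell asked whether an algebraically doubly slice knot with group $\Z$ must be doubly slice, so the answer is no. Ruberman's invariants are defined using characters on the first homology of a cyclic cover, and these knots have none. Hence Theorems~\ref{thm:odd} and~\ref{thm:cyclic} also answer the second question of \cite[\S1]{OP22} for all $n\geq3$: there are strongly algebraically doubly slice knots with metabelian group that are not doubly slice and that escape Ruberman's invariants.

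It has been an open question in every dimension whether a stably doubly slice knot is doubly slice; see \cite[\S1]{Ors17}. Bayer-Fluckiger and Stoltzfus \cite{BS86} proved that this holds for simple odd-dimensional knots with $n>1$. In general it fails.

\begin{theorem}\label{thm:stable}
For every $n\geq1$ there are infinitely many smooth $n$-knots $K$ that are not topologically doubly slice, but for which there is a knot $L$ with both $L$ and $K\#L$ smoothly doubly slice.
\end{theorem}

Thus the relation ``$K\#-K'$ is doubly slice'' is not transitive, in any dimension and in either category. (In \cite{KK26} the words ``stably doubly slice'' have a different meaning, namely stabilisation by $S^2\times S^2$.)

\subsection*{Borromean surgery, signatures and triple products}
Our examples come from Borromean surgery on a doubly slice knot $R$. This operation is due in dimension three to Matveev \cite{Mat87}, Goussarov \cite{Gou99} and Habiro \cite{Hab00}; for higher dimensions see Watanabe \cite{Wat21}. It is performed along a graph with three spherical leaves. If two leaves bound discs on opposite sides of a double slicing, the result is doubly slice. The main new ingredient, Theorem~\ref{thm:key}, is that if all three leaves bound discs on the same side, then the result is stably doubly slice. The stabilising knot is built from three copies of $R$.

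We use two obstructions. The first is a twisted signature in the manner of Casson--Gordon \cite{CG86} and Friedl \cite{Fri04}, which we carry down the derived series using Stallings' theorem. As in \cite{Rub88,OP22}, it is made nonzero by Wall realisation. For classical knots, obstructions at all depths are due to Kim \cite{Kim06}. The second is a triple cup product with twisted coefficients. It is a relative of Levine's cup product condition \cite{Lev83}, and for $n=1$ it is a form of the obstruction of Park and Powell \cite{PP18}. Theorem~\ref{thm:odd}(b) develops Ruberman's observation \cite{Rub88} that double sliceness is largely homotopy theoretic in even dimensions.

\subsection*{Further questions}
Our $2$-knots are detected by a mod $2$ cup product in the infinite cyclic cover, so they do not settle the following.

\begin{question}
Is there a strongly algebraically doubly slice $2$-knot that is not doubly slice and escapes Ruberman's invariants?
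\end{question}

Neither of our obstructions descends to $\mathcal{DC}_n$. This suggests that the group may be more accessible than the doubly slice problem itself.

\begin{question}
For odd $n\geq3$, is every knot satisfying Theorem~\ref{thm:odd}(a)(1) stably doubly slice?
\end{question}

\section{Conventions and preliminary results}

Write $\Lambda=\Z[t,t^{-1}]$ and $\ol f(t)=f(t^{-1})$. Let $M_K$ be the result of surgery on $K$, using the zero framing if $n=1$. A bar over a space denotes its infinite cyclic cover. For a field $\F$ and $\xi\in\F^\times$, let $\F_\xi$ be $\F$ with $t$ acting by $\xi$.

A \emph{double slicing} of $K$ is a pair of \emph{complementary} slice discs $\Delta_\pm$, meaning that their union is unknotted. We call their exteriors $W_\pm$ the \emph{sides}. Each side is a homology circle with boundary $M_K$, and $W_+\cup_{X_K}W_-\simeq S^1$. For $i\geq1$, any abelian group $A$, and $\xi\neq1$, the Mayer--Vietoris sequence gives
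\begin{align}
H_i(\ol X_K;A)&\cong H_i(\ol W_+;A)\oplus H_i(\ol W_-;A),\label{eq:MV1}\\
H^*(M_K;\F_\xi)\cong H^*(X_K;\F_\xi)&\cong H^*(W_+;\F_\xi)\oplus H^*(W_-;\F_\xi).\label{eq:MV2}
\end{align}
A product of classes that all extend over the same side evaluates to zero on $[M_K]$.

A framed sphere $S^j\times D^{n+2-j}\subset X_K$ \emph{bounds in $W_\pm$} if it extends to an embedding of $D^{j+1}\times D^{n+2-j}$ in $W_\pm$. A \emph{framed disc} for it in an $(n+2)$-manifold is an embedded spanning disc that induces its framing. If $x$ has a framed disc $\delta$ meeting a framed sphere $y$ transversely in one point, we call $x$ a \emph{meridian} of $y$. The surgeries on $x$ and $y$ then cancel, within a neighbourhood of $y\cup\delta$.

\subsection{Producing double slicings}

To double slice a knot, it suffices to exhibit it as $\Sigma\cap U$, where $U\subset S^{n+3}$ is unknotted and $\Sigma$ is any smooth hypersurface transverse to $U$ and diffeomorphic to $S^{n+2}$. For $n\geq2$ this is the Schoenflies theorem. For $n=1$, the two sides of $\Sigma$ cap off to homotopy spheres $Y_\pm$ with $Y_+\#Y_-\cong S^4$. Take the connected sum of each side with the opposite homotopy sphere, away from $U$. This makes both sides standard balls, and does not change the pair $(S^4,U)$.

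Boundary connected sums of complementary pairs of discs are complementary. For every knot $J$, the knot $J\#-J$ is doubly slice \cite{Zee65,Sum71}, where $-J$ is the reversed mirror image. Let $E$ be an open ball meeting $J$ in an unknotted disc. Then $J\#-J$ bounds the slice disc $(S^{n+2}\sm E,J\sm E)\times I$, which we call the \emph{fold}.

\begin{lemma}\label{lem:fold}
If $\Delta_\pm$ is a double slicing of $J$, then the fold is complementary to the boundary connected sum of $\Delta_+$ on either summand of $J\#-J$ with $\Delta_-$ on the other.
\end{lemma}

\begin{proof}
The union of the two discs is $\Delta_+\cup(J\times I)\cup\Delta_-$.
\end{proof}

\begin{lemma}\label{lem:ambient}
Let $R$ be doubly slice, and let $x,y\subset X_R$ be disjoint framed spheres that bound in $W_+$ and $W_-$ respectively. Suppose that surgery on $x\cup y$ turns $S^{n+2}$ into a standard sphere. Then the resulting knot is doubly slice. A meridian of $x$ bounds in the new $W_-$, and a meridian of $y$ bounds in the new $W_+$.
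\end{lemma}

\begin{proof}
Transfer each of the two thickened discs to the opposite side. This performs the surgeries on the equator inside $S^{n+3}$, away from the unknot. The meridians bound the cocores of the transferred handles.
\end{proof}

\begin{lemma}\label{lem:spin}
If $K$ is stably doubly slice, then so is its $k$-twist spin $\tau_kK$.
\end{lemma}

\begin{proof}
Twist spinning commutes with connected sum, so it suffices to show that it preserves double sliceness. Let $J=S^{n+2}\cap U$ with $U$ unknotted, and remove a small standard ball centred on $J$. The rotation of the boundary sphere that defines $\tau_kU$ preserves the equator, and restricts there to the rotation that defines $\tau_kJ$. So $\tau_kJ$ is a cross section of $\tau_kU$, which is unknotted.
\end{proof}

\subsection{Two sources of doubly slice knots}

\begin{lemma}\label{lem:Rfj}
Let $1\leq j\leq n$, and let $f\in\Lambda$ satisfy $f(1)=1$. There is a doubly slice $n$-knot $R=R(f,j)$, with framed spheres $e,e^*\subset X_R$ of dimensions $j$ and $n+1-j$ that lift to $\ol X_R$, such that
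\[\widetilde H_*(\ol X_R)=\Lambda/(f)\cdot e\ \oplus\ \Lambda/(\ol f)\cdot e^*.\]
The sphere $e$ bounds in $W_-$ and has a framed disc in $S^{n+2}$. The sphere $e^*$ bounds in $W_+$. If $2\leq j\leq n-1$, the group of $R$ is $\Z$.
\end{lemma}

\begin{proof}
In a ball in the exterior of the unknot, take a Hopf link $x\cup y$ of dimensions $n+1-j$ and $j$, with meridians $e$ and $e^*$ respectively. Write $f$ as a sum of terms $\pm t^i$. By finger moves, arrange that the disc spanning $y$ meets $x$ in one point, of the corresponding sign, for each term. Regard this disc as small discs about those points, joined by thin strips. Drag the strips through the unknot so that, in the infinite cyclic cover with the lifts of $x$ removed, a lift of $y$ is homologous to $fe$.

Each of $x$ and $y$ still has a framed disc in the exterior of the unknot, and in $S^{n+2}$ they still form a Hopf link. Push the disc for $x$ into $W_+$ and the disc for $y$ into $W_-$, and apply Lemma~\ref{lem:ambient} to obtain $R$. The equivariant self-linking numbers vanish, so the surgeries impose the relations $fe=0$ and $\ol fe^*=0$. In the surgered sphere, $e$ is isotopic to a parallel copy of $y$, and so has a framed disc. If $2\leq j\leq n-1$, neither surgery affects the fundamental group.
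\end{proof}

The next lemma is a variant of Kervaire's construction \cite{Ker65}; compare \cite{Rub88,OP22}.

\begin{lemma}\label{lem:kervaire}
Let $n\geq3$. Let $\pi$ be a finitely presented group, normally generated by an element $t$, with $H_1(\pi)\cong\Z$ and $H_2(\pi)=0$. Then $\pi$ is the group of a doubly slice $n$-knot with meridian $t$ and with $\pi_1(W_-)\cong\Z$.
\end{lemma}

\begin{proof}
Since $H_2(\pi)=0$, we can attach $3$-cells to a presentation complex to obtain a finite homology circle $Y$ with group $\pi$. Abelianisation gives a $1$-connected map $Y\to S^1\times S^{n+2}$. Wall's embedding theorem \cite{Wal66} says that a $(2k-m+1)$-connected map from a finite $k$-complex to an $m$-manifold, with $k\leq m-3$, is homotopic to a homotopy equivalence onto a compact codimension zero submanifold $N$ with $\pi_1(\partial N)\cong\pi_1(N)$. Apply this with $k=3$ and $m=n+3$. By van Kampen's theorem the complement of $N$ has group $\Z$.

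Now do surgery on the pair $(S^1\times S^{n+2},\partial N)$ along a circle in $\partial N$ representing $t$. This circle is isotopic in $S^1\times S^{n+2}$ to the first factor, so we obtain $S^{n+3}$ with an unknotted belt sphere. The hypersurface $\partial N$ becomes a homotopy sphere, which is standard because it bounds a contractible manifold. It meets the belt sphere in the required knot, whose sides are $N$ and its complement.
\end{proof}

\section{Borromean surgery and stable double sliceness}

Fix $p,q,r\geq1$ with $p+q+r=n+2$, and put $T=S^q\times S^r$. Let $F\subset T$ be the plumbing of $S^q\times D^r$ and $D^q\times S^r$, so that $B_1=T\sm\Int F$ is a disc. Let $B_0\subset\Int F$ be a small disc, and write $S^p=D_+\cup D_-$ as the union of two hemispheres. Define
\[P=S^p\times T,\qquad H=(S^p\times B_0)\cup(D_+\times F),\qquad H'=P\sm\Int H.\]
Then $H$ is a regular neighbourhood of a wedge of spheres $a\cong S^p$, $b\cong S^q$ and $c\cong S^r$. These are the \emph{leaves}, and they carry the product framings. Identify $F$ with $\{0\}\times F\subset D_+\times F$. Frame the sphere $\beta=\partial F$ by its normal in $F$ together with the $D_+$ directions.

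\begin{definition}
A \emph{Y-graph} $(a,F)$ for a knot $R$ is an embedding of $H$ in $X_R$. \emph{Borromean surgery} on it means surgery on the framed link $a\cup\beta$. The Y-graph is \emph{admissible} if $a$ has a framed disc $\delta\subset S^{n+2}$ that meets $F$ only in an arc from $a\cap F$ to $\beta$. In that case $a$ is a meridian of $\beta$, so the surgery preserves $S^{n+2}$ and produces a new knot $R^H$.
\end{definition}

Three disjoint framed spheres and a tripod joining them give a Y-graph, as follows. Push a finger from the third sphere along the tripod to meet the second, and plumb them to form $F$. Then push a finger from the first sphere along the remaining leg to clasp $\beta$. The result is admissible if the first sphere has a framed disc in $S^{n+2}$ whose interior misses the other spheres and the tripod.

\begin{lemma}\label{lem:replace}
Borromean surgery replaces $H$ by $H'$, glued in by the identity of $\partial H$.
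\end{lemma}

\begin{proof}
Take the tubular neighbourhood $D^{p+1}\times\partial B_1$ of $\beta$ to meet $H$ in $D_+\times\partial B_1$. Surgery replaces it by $S^p\times B_1$, and replaces $S^p\times B_0$ by $D^{p+1}\times\partial B_0$. So $H\cup(D^{p+1}\times\partial B_1)$ is replaced by
\[(D^{p+1}\times\partial B_0)\cup\big(D_+\times(T\sm\Int B_0)\big)\cup(D_-\times B_1).\]
Each copy of $D^{p+1}$ is a collar from $D_+$ to $D_-$. Absorb these collars. The reflection of $S^p$ that exchanges $D_\pm$ then identifies the new piece, relative to the boundary, with $(D_-\times(T\sm\Int B_0))\cup(D_+\times B_1)=H'$.
\end{proof}

\begin{lemma}\label{lem:opposite}
Let $R$ be doubly slice, and let $H$ be a Y-graph whose leaves $b$ and $c$ bound in opposite sides. If Borromean surgery turns $S^{n+2}$ into a standard sphere, then the resulting knot is doubly slice. The double slicing changes only near $H$ and the two discs.
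\end{lemma}

\begin{proof}
Let $N\subset S^{n+3}$ be the union of a bicollar $H\times[-1,1]$ and the two thickened discs. It misses the unknot and meets the equator in $H$.

The hypersurface $T$ splits $S^{q+r+1}$ into $D^{q+1}\times S^r$ and $S^q\times D^{r+1}$. So $b$ and $c$ also bound on opposite sides of $P$ in $\widehat P=S^p\times S^{q+r+1}$. This embeds $N$ in $\widehat P$, with $N\cap P=H$. The two discs cancel the handles $b$ and $c$, so $N$ is isotopic in $\widehat P$ to the product of $S^p$ with a hemisphere. Therefore $\widehat P\sm\Int N$ is diffeomorphic to $N$ relative to the boundary.

Replace $(N,H)$ by $(\widehat P\sm\Int N,H')$. This changes neither $S^{n+3}$ nor the unknot. By Lemma~\ref{lem:replace}, it performs the Borromean surgery on the equator.
\end{proof}

\subsection{Leaves that bound in the same side}

\begin{theorem}\label{thm:key}
Let $R$ be a doubly slice $n$-knot, $n\geq1$, and let $H$ be an admissible Y-graph each of whose leaves bounds in $W_-$. Then $K=R^H$ is stably doubly slice.
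\end{theorem}

\begin{proof}
Choose disjoint open balls $E,E'\subset S^{n+2}$, each meeting $R$ in an unknotted disc and missing $a\cup b$, such that:
\begin{itemize}
\item $E$ misses $c\cup\delta$, and meets $F$ in a small half-disc along $\beta$;
\item $E'$ meets $F$ in a piece $D^r\times D^q$ of the band $c\times D^q\subset F$.
\end{itemize}
Such balls are obtained by thickening arcs from $F$ to $R$. The arcs exist because $F\cup\delta\simeq b\vee c$ does not separate $S^{n+2}$.

Take three copies of $(S^{n+2},R)$, indexed by $1,2,3$, and reverse the orientations of the first and third. Remove $E$ from copies $1$ and $2$, remove $E'$ from copies $2$ and $3$, and glue by the identity maps. This gives $L_0=R_1\#R_2\#R_3=-R\#R\#-R$. Its exterior contains the framed submanifold
\[F^\#=(F\sm E)_1\ \cup\ \big(F\sm(E\cup E')\big)_2\ \cup\ \big((c\times D^q)\sm E'\big)_3 .\]
This is a boundary connected sum $F_1\natural F''$ of two copies of $F$. Here $F_1$ is the given copy in the first summand, and the core spheres of $F''$ are $b_2$ and
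\[\tilde c=(c\sm E')_2\cup(c\sm E')_3.\]
Let $L$ be obtained from $L_0$ by surgery on $a_1\cup\partial F^\#$. The disc $\delta_1$ shows that $a_1$ is a meridian of $\partial F^\#$, so $L$ is a knot in $S^{n+2}$.

\smallskip
\emph{Step 1: $L$ is doubly slice.} Let $\Phi_{12}$ be the fold for $R_1\#R_2$, and use superscripts to indicate the copy in which a disc lies. By Lemma~\ref{lem:fold}, the discs
\[\Delta_-^1\natural\Delta_+^2\natural\Delta_+^3\qquad\text{and}\qquad\Phi_{12}\natural\Delta_-^3\]
are complementary for $L_0$. The sphere $a_1$ bounds in the exterior of the first.

We claim that $\partial F^\#$ bounds in the exterior of the second. The exterior of $\Phi_{12}$ contains the framed disc $(\beta\sm E)\times I$. Since $c$ bounds in $W_-$, the exterior of $\Delta_-^3$ contains $D^{r+1}\times D^q\times D^p$. Inside this lies a framed copy of $D^{r+1}\times S^{q-1}$ with boundary $\partial(c\times D^q)$. The boundary connected sum along $E'$ glues these two pieces along $\beta\cap E'=D^r\times S^{q-1}$, where their framings agree. The second piece is a collar on this region, so the union is a framed disc. Its boundary is $\partial F^\#$, proving the claim. By Lemma~\ref{lem:ambient}, $L$ is doubly slice.

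\smallskip
\emph{Step 2: another description of $L$.} Where $F^\#$ crosses $\partial E$, choose coordinates $(x,y,z)\in\R^{q+r-1}\times\R\times\R^p$ in which $F^\#$ is the band $\{|x|\leq1,\ z=0\}$ and $\partial E$ is $\{y=0\}$. Deleting the part with $|y|<1$ cuts $F^\#$ into $F_1$ and $F''$. The $(p+1)$-disc $\{x=0,\ y^2+|z|^2\leq4\}$ meets each of $\partial F_1$ and $\partial F''$ once. Its boundary $\mu$, framed by the disc, meets $F''$ once. Thus $(\mu,F'')$ is a Y-graph disjoint from $a_1\cup\partial F_1$.

Consider surgery on $L_0$ along $a_1\cup\partial F_1\cup\mu\cup\partial F''$. Slide $\partial F_1$ over $\partial F''$ along the band. It becomes $\partial F^\#$, with its framing, and it now misses the disc. So $\mu$ is a meridian of $\partial F''$, and these two components cancel. The result of the surgery is therefore $L$. Performing the surgery on $a_1\cup\partial F_1$ first, we see that $L$ is obtained from $-K\#R_2\#R_3$ by Borromean surgery on $(\mu,F'')$.

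\smallskip
\emph{Step 3: $K\#L$ is doubly slice.} By Step 2, $K\#L$ is obtained from $(K\#-K)\#(R_2\#R_3)$ by Borromean surgery on $(\mu,F'')$. Choose any double slicing of $K\#-K$. Sum it with the double slicing of $R_2\#R_3$ given by $\Delta_-^2\natural\Delta_+^3$ and the fold $\Phi_{23}$. The leaf $b_2$ bounds in the first side, because $b$ bounds in $W_-$. The leaf $\tilde c$ bounds the framed disc $(c\sm E')\times I$ in the second side. Lemma~\ref{lem:opposite} completes the proof.
\end{proof}

\subsection{The effect on triple products}

Call a Y-graph \emph{null} if it lifts to $\ol X_R$. For $n=1$ these are the null claspers of \cite{GR04}, and the untwisted form of the next formula is familiar; see \cite{Mas03}.

The homology of $P$ is free, and is the direct sum of $H_*(H)$ and the span of the four products of two or three leaves. Choose a chain retraction $\rho\colon C_*(P)\to C_*(H)$ that kills these four classes. Since $H'$ is a regular neighbourhood of a wedge of parallel copies of the leaves, $\rho$ restricts to a chain equivalence on $H'$.

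Now let $H$ be null and admissible, and put $K=R^H$. Use $\rho$ on each lift of $P$ and the identity elsewhere. This gives a $\Lambda$-chain retraction of the cover of $X_R\cup_HP$ onto $\ol X_R$. It restricts to a chain equivalence $\rho\colon C_*(\ol X_K)\to C_*(\ol X_R)$, and the same holds for the surgery manifolds. We use $\rho$ to identify homology and cohomology groups for $K$ with those for $R$.

\begin{lemma}\label{lem:triple}
For $i=1,2,3$, let $u_i\in H^*(M_R;\F_{\xi_i})$ have positive degree. Suppose that the degrees sum to $n+2$ and that $\xi_1\xi_2\xi_3=1$. Then
\[\langle u_1u_2u_3,[M_K]\rangle=\langle u_1u_2u_3,[M_R]\rangle\pm\sum_{\sigma\in S_3}\eps_\sigma\,u_{\sigma(1)}(a)\,u_{\sigma(2)}(b)\,u_{\sigma(3)}(c).\]
Here the leaves are taken in a single lift of $H$, and $\eps_\sigma$ is the sign given by graded commutativity.
\end{lemma}

\begin{proof}
In $M_R\cup_HP$ we have $[M_K]=[M_R]\pm[P]$. The restriction of $\rho^*u_i$ to $P$ is the combination of the generators of the three spherical factors with coefficients $u_i(a),u_i(b),u_i(c)$. Evaluate the product on $[P]$.
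\end{proof}

\section{Homology equivalences and signature obstructions}

\subsection{Odd dimensions}

Let $\pi$ be a knot group whose commutator subgroup $\pi'$ is finitely generated, and let $\ell$ be a prime. Write $\gamma_j$ for the mod $\ell$ lower central series. Put $G=\pi'/\gamma_j\pi'$, a finite $\ell$-group, and $\Gamma=\pi/\gamma_j\pi'=\Z\ltimes G$. Given a unitary representation $\alpha$ of $\Gamma$ and $z\in S^1$, let $\alpha_z$ be its product with the character $t\mapsto z$ of $\Z$.

\begin{proposition}\label{prop:obstruction}
Let $K$ be a doubly slice $n$-knot, $n\geq2$, with group $\pi$. Suppose that the $\Lambda$-module $H_1(\ol X_K)$ is indecomposable. Then $\pi\to\Gamma$ extends over one of the sides $V$. If $\alpha$ has finite image, then $H_*(V;\alpha_z)=0$ for all but finitely many $z$.
\end{proposition}

\begin{proof}
By \eqref{eq:MV1}, there is a side $V$ for which $H_1(\ol X_K)\to H_1(\ol V)$ is an isomorphism, and $H_2(\ol X_K;\F_\ell)\to H_2(\ol V;\F_\ell)$ is onto. So $\pi'\to\pi_1(\ol V)$ is an isomorphism on $H_1(-;\F_\ell)$ and onto on $H_2(-;\F_\ell)$. Stallings' theorem \cite{Sta65} says that such a map is an isomorphism modulo every $\gamma_j$. This gives the extension.

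The rest is the argument of \cite[Lemma 4]{CG86}. Choose $\nu>0$ so that $s=t^\nu$ is central in $\Gamma$ and $\alpha(s)=1$. The $\Gamma$-cover $\widetilde V$ has a finite free chain complex over $\Z[s^{\pm1}]$. Since $V$ is a homology circle, $H_*(\ol V;\F_\ell)$ is finite dimensional. So is $H_*(\widetilde V;\F_\ell)$, because $\F_\ell[G]$ has a finite filtration with trivial quotients. Hence the chain complex is acyclic over $\F_\ell(s)$, and therefore over $\Q(s)$. Thus $H_*(\widetilde V;\C)$ is finite dimensional.

Each irreducible summand of $\alpha_z$ is a summand of the representation induced from the character $s\mapsto z^\nu$. So $H_*(V;\alpha_z)=0$ unless $z^{\pm\nu}$ is an eigenvalue of $s$ on $H_*(\widetilde V;\C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}(a)]
Write $n=2k-1$ with $k\geq2$, and put $\eps=(-1)^{k+1}$.

\smallskip
\emph{The groups.} For $d=1$, take a prime $\ell\equiv1\pmod{15}$, and let $\pi=\Z\ltimes\F_\ell$, where $t$ acts by an element of order $15$.

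For general $d$, take $\ell=3$ and an odd integer $m$ with at least three distinct prime factors. Write the cyclotomic polynomial as $\Phi_m=t^e+\sum_{i<e}c_it^i$. Let $\pi$ be the semidirect product in which $t$ acts on the free group on $x_0,\dots,x_{e-1}$ by
\[x_i\mapsto x_{i+1}\quad(i<e-1),\qquad x_{e-1}\mapsto x_0^{-c_0}\cdots x_{e-1}^{-c_{e-1}}.\]
This is an automorphism since $c_0=1$, and $t$ normally generates $\pi$ since $\Phi_m(1)=1$.

In both cases $H_2(\pi')=0$ and $t-1$ is invertible on $H_1(\pi')$. By the Wang sequence, Lemma~\ref{lem:kervaire} applies. Let $J$ be the doubly slice knot that it provides. The module $A=H_1(\pi')$ is $\F_\ell$ or $\Lambda/(\Phi_m)$, and so is indecomposable. For a prime power $r$ we have $A/(t^r-1)A=0$. This is clear in the first case, and is the computation of \cite[Theorem 1.2]{Liv02} in the second. Hence every knot with group $\pi$ satisfies (2). Varying $\ell$, respectively $m$, gives infinitely many groups.

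\smallskip
\emph{The representation.} Choose $1\neq g\in\pi^{(d)}$. As $\pi'$ is residually an $\ell$-group, we can choose $j$ so that $g$ survives in $G$. The order $\nu$ of $t$ acting on $G$ is odd. Indeed, in the second case $t^m$ acts trivially on $H_1(G;\F_\ell)$, and so has $\ell$-power order on $G$. Thus $Q=\Gamma/\langle t^\nu\rangle$ has odd order, and so $g$ is not conjugate to $g^{-1}$ in $Q$. Hence $Q$ has an irreducible unitary representation $\alpha$ whose character $\chi$ is not real at $g$.

Choose a set $C$ of conjugates of $g$ in $\pi$ that maps bijectively to the conjugacy class of $g$ in $Q$. For a large integer $N$, put
\[v=N\sum_{h\in C}(h-1),\qquad w=v+\eps\ol v.\]
By Schur's lemma, $\alpha(v)$ is the scalar $N|C|(\chi(g)/\chi(1)-1)$, whose real and imaginary parts are both nonzero. So $\alpha(w)$ is a nonzero scalar proportional to $N$. It is real if $\eps=1$ and imaginary if $\eps=-1$.

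\smallskip
\emph{The knot.} Start with a trivial framed link of two $k$-spheres in a ball in $X_J$. For each term $h-1$ of $v$, perform on each component a finger move through itself along a loop representing $h$, and a move of the opposite sign along a trivial loop, as in \cite[Theorem 5.8]{Wal70}. We obtain null-homotopic framed spheres $a$ and $c$. Each has equivariant self-linking number $w$, and their mutual linking number is zero.

Since $\pi_1(W_-)\cong\Z$, each $h$ is trivial in $W_-$. So the Whitney trick, applied to the traces of the moves, shows that $a$ and $c$ bound in $W_-$. Let $b$ be a circle representing $g$. It bounds an embedded disc in $W_-$, and we use this disc to frame it. In $S^{n+2}$ the finger moves cancel in pairs, so there $a\cup c$ is a trivial framed link. By general position, the spheres $a,b,c$ and a tripod form an admissible null Y-graph $H$. Let $K=J^H$. It is stably doubly slice by Theorem~\ref{thm:key}, and strongly algebraically doubly slice by Proposition~\ref{prop:abelian} below.

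The sphere $\beta$ consists of two oppositely oriented parallel copies of $c$, tubed together along $b$, and $a$ clasps it once. So the trace $Z$ of the surgery, a cobordism from $M_J$ to $M_K$, is obtained by attaching two $(k+1)$-handles along null-homotopic spheres. With suitable orientations and base paths, their intersection matrix over $\Z[\pi]$ is
\[U=\begin{pmatrix}w&1\\ \eps&(1-g)w(1-g^{-1})\end{pmatrix}.\]
The handles and their duals have index at least $3$, so $K$ has group $\pi$. The trace of the surgery on $X_J$ retracts to $X_J$, giving a map $X_K\to X_J$ that is the identity on the boundary. This map is a homology equivalence over any quotient group ring over which $U$ is invertible. Over $\Z[\pi/\pi^{(d)}]$ we have $w=0$, so $U$ is hyperbolic. This proves (1), and also shows that $\sgn Z=0$.

\smallskip
\emph{The obstruction.} The entries of $U$ lie in $\Z[\pi']$, so $\alpha_z(U)=\alpha(U)$. Multiply this matrix by $i$ if $\eps=-1$, and diagonalise $S=(1-\alpha(g))(1-\alpha(g))^*$. The hermitian form splits into blocks congruent to
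\[\begin{pmatrix}\sigma&1\\1&\sigma\lambda\end{pmatrix},\]
where $\lambda\geq0$ runs over the eigenvalues of $S$, and $\sigma\neq0$ is real and proportional to $N$. For large $N$, such a block has signature $0$ if $\lambda=0$, and signature $2\sgn\sigma$ otherwise. As $\alpha(g)\neq1$, we conclude that $\sgn(Z;\alpha_z)\neq0$ for every $z$.

Suppose that $K$ is doubly slice. Proposition~\ref{prop:obstruction} provides sides $V_K$ and $V_J$, and a root of unity $z$ for which both are $\alpha_z$-acyclic. By Novikov additivity, the closed manifold $Y=V_J\cup Z\cup V_K$ has $\sgn Y=0$ and $\sgn(Y;\alpha_z)\neq0$. But $\alpha_z$ has finite image, and the reduced oriented bordism of a finite group is torsion. Therefore $\sgn(Y;\alpha_z)=\dim\alpha\cdot\sgn Y$, a contradiction.
\end{proof}

\begin{remark}
We have avoided the groups $\Z\ltimes A$ with $A=\Lambda/(\Phi_m)$ that appear in the arXiv version of \cite{OP22}. Their second homology is the group of coinvariants of $\bigwedge^2A$, which is infinite, so they do not satisfy Kervaire's conditions. The proof above does not depend on that construction.
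\end{remark}

\subsection{Even dimensions}

We use the following result of Cappell and Shaneson \cite[\S2]{CS74}. Consider a degree one normal map of odd dimension at least $5$, whose target has a group surjecting onto $\Z$, and which is a $\Lambda$-homology equivalence on the boundary. If its surgery obstruction in $L_*(\Lambda)$ vanishes, then it is normally bordant, relative to the boundary, to a $\Lambda$-homology equivalence that is an isomorphism on fundamental groups.

\begin{proof}[Proof of Theorem~\ref{thm:odd}(b)]
Let $J$ be the doubly slice knot, and let $f\colon X'\to X$ be the given map, where $\{X,X'\}=\{X_K,X_J\}$. It has degree one, so it is onto on fundamental groups. It is an integral homology equivalence, so it underlies a normal map relative to the boundary.

Since $X$ is a homology circle, the surgery obstruction maps
\[[X/\partial,G/TOP]\to L_{n+2}(\Lambda),\qquad[(X\times I)/\partial,G/TOP]\to L_{n+3}(\Lambda)\]
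are bijections, as they are for $S^1\times D^{n+1}$. The obstruction of $f$ vanishes, so $f$ is normally bordant to the identity, and the bordism can be chosen to have zero obstruction in $L_{n+3}(\Lambda)$. As $n+3$ is odd, we obtain a $\Lambda$-homology cobordism $Z$ between $X_K$ and $X_J$, relative to the boundary, with $\pi_1(Z)\cong\pi_1(X)$. Both ends of $Z$ surject onto its fundamental group.

Let $W_\pm$ be the sides of $J$, and put $W_\pm'=W_\pm\cup_{X_J}Z$. These are homology circles whose groups are normally generated by the meridian. Filling in $D^{n+1}\times D^2$ therefore gives topological balls, so $W'_\pm$ are exteriors of slice discs for $K$. The union $W'_+\cup_{X_K}W'_-$ has the $\Lambda$-homology of a circle. By van Kampen's theorem and the two surjections, its group is a quotient of $\pi_1(W_+\cup_{X_J}W_-)\cong\Z$. So it is homotopy equivalent to a circle, and the union of the two discs is unknotted by Stallings' unknotting theorem \cite{Sta63}.
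\end{proof}

\section{Non doubly slice knots from triple products}

Suppose that the reduced homology of $\ol X_K$ is a direct sum of modules $\Lambda/(f)$, and let $\xi\neq1$. By the universal coefficient theorem, each summand of $H_i(\ol X_K)$ with $f(\xi)=0$ contributes one copy of $\F$ to $H^i(M_K;\F_\xi)$ and one to $H^{i+1}(M_K;\F_\xi)$. The first is detected by evaluation on the generator. The other summands contribute nothing.

\subsection{Dimensions one and two}

\begin{proposition}\label{prop:low}
Theorem~\ref{thm:stable} holds for $n=1$ and $n=2$.
\end{proposition}

\begin{proof}
Let $\F=\F_8$. Let $\zeta_1,\zeta_2,\zeta_3\in\F$ be the roots of $t^3+t+1$. They are seventh roots of unity with product $1$, and they are permuted cyclically by the Frobenius automorphism. None of their inverses is a root. For an integer $N$, put
\[f=t^3-t+1+2N(t-1),\]
and let $R=R(f,1)$ be the classical knot of Lemma~\ref{lem:Rfj}. Each $H^1(M_R;\F_{\zeta_i})$ is one dimensional, spanned by a class $u_i$ with $u_i(e)=1$. Since $e$ bounds in $W_-$, \eqref{eq:MV2} shows that each $u_i$ extends over $W_+$. So $\langle u_1u_2u_3,[M_R]\rangle=0$.

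Take three parallel copies of $e$. Join them by a tripod that misses the interior of the framed disc for the first copy, and winds around $R$ so that the leaves lift to $e,te,t^2e$. This gives an admissible null Y-graph $H$. By Theorem~\ref{thm:key}, $K=R^H$ is stably doubly slice. By Lemma~\ref{lem:triple},
\[\langle u_1u_2u_3,[M_K]\rangle=\det(\zeta_i^{\,j-1})_{1\leq i,j\leq3}\neq0.\]
Suppose that $K$ is doubly slice. By \eqref{eq:MV2}, $u_1$ extends over some side $W$. The Frobenius automorphism shows that the three groups $H^1(W;\F_{\zeta_i})$ have the same dimension. So $u_2$ and $u_3$ also extend over $W$, and the triple product vanishes, a contradiction. The Alexander polynomial of $K$ is $f\ol f$, so varying $N$ gives infinitely many knots.

For $n=2$, take $K'=\tau_7K$, which is stably doubly slice by Lemma~\ref{lem:spin}. By Zeeman's theorem \cite{Zee65}, $M_{K'}$ is the mapping torus of a generating deck transformation of the $7$-fold branched cover $\Sigma$ of $K$. The torus $\partial X_K$ is $\F_{\zeta_i}$-acyclic, so the $u_i$ come from $H^1(X_K,\partial X_K;\F_{\zeta_i})$. Lift them to the $7$-fold cover and extend by zero. Since $7$ is invertible in $\F$, we obtain generators of three one dimensional eigenspaces of $H^1(\Sigma;\F)$, and their product is nonzero.

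The $7$-fold cyclic cover of $M_{K'}$ is $\Sigma\times S^1$. So, after possibly inverting all the $\zeta_i$, each $H^1(M_{K'};\F_{\zeta_i})$ is spanned by one class $u_i'$. Moreover $\theta u_1'u_2'u_3'\neq0$, where $\theta$ generates $H^1(M_{K'};\F)$. If $K'$ were doubly slice then, as before, the $u_i'$ would all extend over one side. The class $\theta$ extends over both sides, so this is a contradiction. Finally, $|H_1(\Sigma)|=|\prod_{\omega^7=1}f(\omega)|^2$ is unbounded as $N$ varies, so we obtain infinitely many $2$-knots.
\end{proof}

\subsection{Knots with infinite cyclic group}

In higher dimensions, the three classes in a triple product may have different degrees. We use auxiliary products to force them onto the same side.

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
Put $m=n-1\geq3$. Let $\F=\F_\ell$ for a prime $\ell>2^{2^m}$. Define
\[\zeta_i=2^{2^{i-1}}\quad(1\leq i<m),\qquad\zeta_m=(\zeta_1\cdots\zeta_{m-1})^{-1},\qquad\xi_j=\zeta_1\cdots\zeta_j.\]
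The products of the $\zeta_i$ over the proper nonempty subsets of $\{1,\dots,m\}$ are the elements $2^{\pm s}$ with $1\leq s<2^{m-1}$. So they are distinct and different from $1$.

By the Chinese remainder theorem, there is a polynomial $f_1\in1+(t-1)\Z[t]$ of degree $m$ whose roots modulo $\ell$ are $\zeta_1,\dots,\zeta_m$, and whose reduction modulo $2$ is irreducible of degree $m$. In particular $f_1$ is irreducible. There are infinitely many choices, since we may add multiples of $2\ell(t-1)$. For $2\leq j\leq m-2$, choose a linear polynomial $f_j$ with $f_j(1)=1$ and with root $\xi_j$ modulo $\ell$.

\smallskip
\emph{The knot.} Let $R_0$ be the connected sum of the knots $R(f_j,j+1)$ for $1\leq j\leq m-2$. Their spheres $e_j$ and $e_j^*$ have dimensions $j+1$ and $n-j$. Using distinct parallel copies of these spheres, form disjoint Y-graphs
\[H_j\text{ with leaves }(e_1,e_j,e_{j+1}^*)\quad(1\leq j\leq m-3),\qquad H\text{ with leaves }(e_1,e_1,e_{m-2}).\]
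In each case the dimensions sum to $n+2$. Choose the tripods so that, in some lift of each Y-graph, the leaves are the named generators of $H_*(\ol X_{R_0})$. Parallel copies of $e_1$ have disjoint framed discs in the first summand of $S^{n+2}$. So, by general position, each Y-graph is admissible using a disc that misses the others. The leaves also bound disjoint discs in the sides: the $e_j$ in $W_-$, and the $e_j^*$ in $W_+$.

By Lemma~\ref{lem:opposite}, surgery on all the $H_j$ yields a doubly slice knot $R$, and the leaves of $H$ still bound in its side $W_-$. By Theorem~\ref{thm:key}, $K=R^H$ is stably doubly slice. It is strongly algebraically doubly slice by Proposition~\ref{prop:abelian}. All leaves have dimension between $2$ and $n-2$, so the pieces removed and inserted are simply connected, as are their boundaries. Hence $K$ has group $\Z$. Also $H_2(\ol X_K)\cong\Lambda/(f_1)$, so we obtain infinitely many knots.

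\smallskip
\emph{The products.} Modulo $\ell$, the roots of the $f_j$ and the $\ol{f_j}$ are products over distinct subsets of $\{1,\dots,m\}$. So for each such root $\xi$, the space $H^*(M_K;\F_\xi)$ has total dimension two. Choose classes
\[u_i\in H^2(M_K;\F_{\zeta_i}),\qquad w_j\in H^{j+1}(M_K;\F_{\xi_j}),\qquad w_j^*\in H^{n-j}(M_K;\F_{\xi_j^{-1}})\]
with $u_i(e_1)=w_j(e_j)=w_j^*(e_j^*)=1$. Thus $w_1=u_1$, and each class vanishes on all the other generators. We claim that
\begin{equation}\label{eq:products}
u_{j+1}w_jw_{j+1}^*\neq0\quad(1\leq j\leq m-3),\qquad u_{m-1}u_mw_{m-2}\neq0.
\end{equation}
Each of these products vanishes on $M_{R_0}$. Indeed, after exchanging the sides in one summand if necessary, its three factors extend over the same side. Now apply Lemma~\ref{lem:triple}. Only $H_j$ contributes to the first product, since no other Y-graph has the leaf $e_{j+1}^*$. Only $H$ contributes to the second, since its factors vanish on all starred leaves. Classes of degree two commute, so each contribution is $\pm1$, $\pm2$ or $\pm6$. This proves \eqref{eq:products}.

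\smallskip
\emph{The obstruction.} Suppose that $K$ is doubly slice. Each side has Euler characteristic zero. So by \eqref{eq:MV2}, for each root $\xi$, the whole of the two dimensional space $H^*(M_K;\F_\xi)$ comes from a single side. We say that $\xi$ \emph{belongs} to that side.

We have $H_1(\ol X_K)=0$, and $H_2(\ol X_K)\cong\Lambda/(f_1)$ is indecomposable. By \eqref{eq:MV1}, one side has no first or second $\Lambda$-homology. Hence $\zeta_1,\dots,\zeta_m$ all belong to the other side $W$. Suppose that $\xi_j$ belongs to $W$, where $j\leq m-3$. Then $u_{j+1}w_j\in H^*(M_K;\F_{\xi_{j+1}})$ extends over $W$, and it is nonzero by \eqref{eq:products}. So $\xi_{j+1}$ belongs to $W$. Starting from $\xi_1=\zeta_1$, induction shows that $\xi_{m-2}$ belongs to $W$. Now $u_{m-1}$, $u_m$ and $w_{m-2}$ all extend over $W$, contradicting \eqref{eq:products}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
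Use Proposition~\ref{prop:low} for $n\leq2$, Theorem~\ref{thm:odd}(a) for $n=3$, and Theorem~\ref{thm:cyclic} for $n\geq4$.
\end{proof}

\section{Abelian obstructions and null Borromean surgery}\label{sec:abelian}

The \emph{Blanchfield complex} of $K$ is the reduced part of the symmetric Poincar\'e complex of $(X_K,\partial X_K)$ over $\Lambda$; see \cite{Ors17}. Following \cite[\S5]{OP22}, $K$ is \emph{strongly algebraically doubly slice} if this complex has two complementary algebraic nullcobordisms whose images in cohomology are closed under the cup product. Doubly slice knots have this property. It implies algebraic double sliceness in the sense of \cite{Sum71}.

The cup product condition is Levine's \cite{Lev83}, and concerns the ring $H^*(\ol X_K;\F)$ for a field $\F$. If one instead uses the product on reduced $H^*(X_K;\Lambda)\subset H^*_c(\ol X_K)$, the condition always holds. Indeed, $\sum_k(u\cup t^kv)s^k$ is then a Laurent polynomial in $s$ that is annihilated by a primitive integer polynomial, and so is zero.

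\begin{proposition}\label{prop:abelian}
Let $H$ be an admissible null Y-graph for $R$, and put $K=R^H$. Then $\rho$ identifies the Blanchfield complexes of $K$ and $R$. It also identifies the rings $H^*(\ol X_K;\F)$ and $H^*(\ol X_R;\F)$ for every field $\F$. In particular, if $R$ is doubly slice then $K$ is strongly algebraically doubly slice.
\end{proposition}

\begin{proof}
Put $Y=X_R\cup_HP$, in which $[X_K]=[X_R]\pm[P]$ relative to the boundary. Ranicki's symmetric construction \cite{Ran80} is natural and additive. So the two symmetric structures differ, under $\rho$, by the image of the class $\rho^\%\phi_P\in Q^{n+2}(C_*(H))$, where $\phi_P$ is the symmetric structure of $P$.

The complex $C_*(H)$ is equivalent to a sum of four copies of $\Z$, in degrees $0,p,q,r$. The degrees of two different summands never add up to $n+2$. So $Q^{n+2}(C_*(H))$ is the direct sum of the $Q$-groups of the four summands. The component of $\rho$ in each summand factors, up to chain homotopy, through the projection of $P$ to a spherical factor or to a point. This projection kills $[P]$, so by naturality $\rho^\%\phi_P=0$.

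Now let $u,v\in H^*(\ol X_R;\F)$. The class $\rho^*u\cup\rho^*v-\rho^*(u\cup v)\in H^*(\ol Y;\F)$ vanishes on $\ol X_R$. It therefore comes from
\[H^*(\ol Y,\ol X_R;\F)\cong H^*(P,H;\F)\otimes\F[[t,t^{-1}]].\]
Every nonzero element of $\F[t^{\pm1}]$ acts surjectively on this module, whereas some nonzero element annihilates $H^*(\ol X_K;\F)$. So the class restricts to zero on $\ol X_K$, and $\rho^*$ is a ring isomorphism.
\end{proof}

\begin{thebibliography}{Gou99}

\bibitem[BS86]{BS86} E. Bayer-Fluckiger and N. W. Stoltzfus, \emph{Stably hyperbolic $\varepsilon$-Hermitian forms and doubly sliced knots}, J. Reine Angew. Math. 366 (1986), 129--135.

\bibitem[CG86]{CG86} A. Casson and C. McA. Gordon, \emph{Cobordism of classical knots}, in: \`A la recherche de la topologie perdue, Birkh\"auser, 1986, 181--199.

\bibitem[CS74]{CS74} S. E. Cappell and J. L. Shaneson, \emph{The codimension two placement problem and homology equivalent manifolds}, Ann. of Math. 99 (1974), 277--348.

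\bibitem[Fri04]{Fri04} S. Friedl, \emph{Eta invariants as sliceness obstructions and their relation to Casson--Gordon invariants}, Algebr. Geom. Topol. 4 (2004), 893--934.

\bibitem[Gou99]{Gou99} M. Goussarov, \emph{Finite type invariants and $n$-equivalence of $3$-manifolds}, C. R. Acad. Sci. Paris S\'er. I Math. 329 (1999), 517--522.

\bibitem[GR04]{GR04} S. Garoufalidis and L. Rozansky, \emph{The loop expansion of the Kontsevich integral, the null-move and $S$-equivalence}, Topology 43 (2004), 1183--1210.

\bibitem[Hab00]{Hab00} K. Habiro, \emph{Claspers and finite type invariants of links}, Geom. Topol. 4 (2000), 1--83.

\bibitem[Ker65]{Ker65} M. A. Kervaire, \emph{Les n\oe uds de dimensions sup\'erieures}, Bull. Soc. Math. France 93 (1965), 225--271.

\bibitem[Kim06]{Kim06} T. Kim, \emph{New obstructions to doubly slicing knots}, Topology 45 (2006), 543--566.

\bibitem[KK26]{KK26} S.-G. Kim and T. Kim, \emph{Doubly slicing knots and embedding $3$-manifolds in $4$-manifolds}, arXiv:2602.04334.

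\bibitem[Lev83]{Lev83} J. P. Levine, \emph{Doubly sliced knots and doubled disk knots}, Michigan Math. J. 30 (1983), 249--256.

\bibitem[Liv02]{Liv02} C. Livingston, \emph{Seifert forms and concordance}, Geom. Topol. 6 (2002), 403--408.

\bibitem[Mas03]{Mas03} G. Massuyeau, \emph{Cohomology rings, Rochlin function, linking pairing and the Goussarov--Habiro theory of three-manifolds}, Algebr. Geom. Topol. 3 (2003), 1139--1166.

\bibitem[Mat87]{Mat87} S. V. Matveev, \emph{Generalized surgeries of three-dimensional manifolds and representations of homology spheres}, Mat. Zametki 42 (1987), 268--278.

\bibitem[OP22]{OP22} P. Orson and M. Powell, \emph{Doubly slice knots and metabelian obstructions}, J. Topol. Anal. 14 (2022), 847--873. References are to arXiv:1909.08127.

\bibitem[Ors17]{Ors17} P. Orson, \emph{Double $L$-groups and doubly slice knots}, Algebr. Geom. Topol. 17 (2017), 273--329.

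\bibitem[PP18]{PP18} J. Park and M. Powell, \emph{A ribbon obstruction and derivatives of knots}, arXiv:1802.00582.

\bibitem[Ran80]{Ran80} A. A. Ranicki, \emph{The algebraic theory of surgery II}, Proc. London Math. Soc. 40 (1980), 193--283.

\bibitem[Rub83]{Rub83} D. Ruberman, \emph{Doubly slice knots and the Casson--Gordon invariants}, Trans. Amer. Math. Soc. 279 (1983), 569--588.

\bibitem[Rub88]{Rub88} D. Ruberman, \emph{The Casson--Gordon invariants in high-dimensional knot theory}, Trans. Amer. Math. Soc. 306 (1988), 579--595.

\bibitem[Sta63]{Sta63} J. Stallings, \emph{On topologically unknotted spheres}, Ann. of Math. 77 (1963), 490--503.

\bibitem[Sta65]{Sta65} J. Stallings, \emph{Homology and central series of groups}, J. Algebra 2 (1965), 170--181.

\bibitem[Sum71]{Sum71} D. W. Sumners, \emph{Invertible knot cobordisms}, Comment. Math. Helv. 46 (1971), 240--256.

\bibitem[Wal66]{Wal66} C. T. C. Wall, \emph{Classification problems in differential topology IV: Thickenings}, Topology 5 (1966), 73--94.

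\bibitem[Wal70]{Wal70} C. T. C. Wall, \emph{Surgery on compact manifolds}, Academic Press, 1970.

\bibitem[Wat21]{Wat21} T. Watanabe, \emph{Addendum to: Some exotic nontrivial elements of the rational homotopy groups of $\mathrm{Diff}(S^4)$ (homological interpretation)}, arXiv:2109.01609.

\bibitem[Zee65]{Zee65} E. C. Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. 115 (1965), 471--495.

\end{thebibliography}
\end{document}
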